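\documentclass[11pt]{article}
\usepackage[a4paper, margin=1in]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{paralist}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}^2}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\RS}{\mathcal{R}}
\newcommand{\BS}{\mathcal{B}}
\newcommand{\Ror}{\mathcal{R}^{\mathrm{or}}}
\newcommand{\Bor}{\mathcal{B}^{\mathrm{or}}}
\newcommand{\SE}{\mathrm{SE}(3)}
\newcommand{\wt}{\widetilde}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

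\title{On the Realization Spaces of Diameter Graphs\\ and Reuleaux Polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gr\"unbaum, Heppes and Straszewicz (1956/1957) proved V\'azsonyi's conjecture that the diameter graph of $n$ points in $\R^3$ has at most $2n-2$ edges. Swanepoel and Perlstein \& Pinchasi (2008) found a topological reason: Such a graph embeds into the projective plane so that exactly its odd cycles are non-contractible.

We prove the converse, and thus characterize the diameter graphs in $\R^3$. In particular, we prove the conjecture of Montejano, Pauli, Raggi \& Rold\'an-Pensado (2020) that every strongly involutive self-dual $3$-polytope can be realized as a Reuleaux polyhedron. The main tool is the degeneracy argument that Rastanawi, Sinn \& Ziegler developed for realization spaces of polytopes. It shows that the diameter equations of every finite set in $\R^3$ have a Jacobian of full rank.

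We also obtain an isotopy theorem: Up to congruence, the Reuleaux polyhedra of a given type with $n$ vertices form a connected manifold of dimension $n-4$.
\end{abstract}

\section{Introduction}\label{sec:intro}

The \emph{diameter graph} of a finite set of points joins two of the points if their distance is the largest one that occurs in the set. Its study starts with Hopf \& Pannwitz \cite{HP}, who observed in 1934 that for $n$ points in the plane it has at most $n$ edges. For $\R^3$, V\'azsonyi (see Erd\H{o}s \cite{Erdos}) conjectured the bound $2n-2$, which was established independently by Gr\"unbaum \cite{Gruenbaum}, Heppes \cite{Heppes} and Straszewicz \cite{Straszewicz}. This leaves the question that Steinitz \cite{SR} answered for the graphs of $3$-polytopes:
\emph{Which graphs are diameter graphs in $\R^3$, and what do their spaces of realizations look like?}

Necessary conditions are known. Swanepoel \cite{Swanepoel} and Perlstein \& Pinchasi \cite{PP} showed that a diameter graph in $\R^3$ has a \emph{parity embedding}, that is, an embedding into the projective plane in which the odd cycles are non-contractible and the even cycles are contractible. Kupitz, Martini \& Perles \cite{KMP} described the sets of diameter $1$ with $2n-2$ diameters in terms of the intersection of the unit balls around their points, and proved that the face structure of this body has an involutory self-duality without fixed points.

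If this face structure is that of a $3$-polytope, then the body is a \emph{Reuleaux polyhedron}: an intersection of unit balls whose vertices are exactly the centers of the balls. Montejano \& Rold\'an-Pensado \cite{MR} turn Reuleaux polyhedra into bodies of constant width, in the way in which the Meissner bodies arise from the Reuleaux tetrahedron. The self-duality assigns to each vertex $v$ the facet $\tau(v)$ with center $v$. It is a \emph{strong involution}, that is, a bijection from vertices to facets with
\[
  v\in\tau(w)\iff w\in\tau(v) \qquad\text{and}\qquad v\notin\tau(v).
\]
Montejano, Pauli, Raggi \& Rold\'an-Pensado \cite{MPRR} conjectured that there is no further restriction:
\emph{Every $3$-polytope with a strong involution can be realized as a Reuleaux polyhedron.}
They found numerical realizations for up to $14$ vertices, and proved that degenerate realizations, in which vertices may coincide, always exist. Bracho, Montejano, Pauli \& Ram\'irez Alfons\'in \cite{BMPR} showed how to generate all the combinatorial types. If the centers are not required to be the vertices, then every $3$-polytope can be realized by an intersection of unit balls, by a theorem of Almohammad, L\'angi \& Nasz\'odi \cite{ALN}. To our knowledge, both the conjecture and the general question have remained open.

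We approach them with the method of Rastanawi, Sinn \& Ziegler \cite{RSZ}, which builds on work of Robertson \cite{Robertson} and of Borisov, Dickinson \& Hastings \cite{BDH}. They describe a polytope by one quadratic equation for each vertex-facet incidence. Their Degeneracy Criterion orders the nodes of the incidence graph so that each node has only few later neighbors. This makes the Jacobian block triangular, and convexity forces the blocks to have full rank. We show that the same mechanism works for the equations $\|p_v-p_w\|^2=1$ of a diameter graph (Theorem~\ref{thm:rank}). While in \cite{RSZ} the full rank serves to compute dimensions, we use it to construct realizations: It allows us to delete edges and to split vertices. This yields that
\begin{compactitem}
\item a graph with at least one edge is a diameter graph in $\R^3$ \emph{if and only if} it has a parity embedding (Theorem~\ref{thm:main}),
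\item the extremal graphs for V\'azsonyi's problem are exactly the non-bipartite quadrangulations of the projective plane (Corollary~\ref{cor:extremal}), and
\item the conjecture of Montejano et al.\ is true (Theorem~\ref{thm:reuleaux}).
\end{compactitem}

Steinitz also proved that any two realizations of a $3$-polytope can be deformed into each other, up to a reflection. In Section~\ref{sec:isotopy} we combine his reduction method with Smith theory and with our existence theorem. We find that, up to congruence,
\begin{compactitem}
\item the intersections of unit balls that realize a $3$-polytope with $f_1$ edges form an open ball of dimension $f_1$ (Corollary~\ref{cor:ballpoly}), and
\item the Reuleaux polyhedra of a given type with $n$ vertices form a connected manifold of dimension $n-4$, which has the mod~$2$ homology of a point (Theorems~\ref{thm:isotopy} and~\ref{thm:reuleaux}).
\end{compactitem}
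We do not know whether this last manifold is always a ball. Section~\ref{sec:negative} shows that the method stops at dimension~$3$.

\section{Realization Spaces of Diameter Graphs}\label{sec:spaces}

Graphs are finite and simple unless stated otherwise, and $N(v)$ is the set of neighbors of $v$. We write $B(x)$ and $S(x)$ for the closed unit ball and the unit sphere with center $x\in\R^3$, and $\SE$ for the group of orientation-preserving isometries of $\R^3$. For a family of points $(p_v)$ we put
\[
  [v,a,b,c]:=\det(p_a-p_v,\;p_b-p_v,\;p_c-p_v).
\]

\begin{definition}[Realization space]
Let $G=(V,E)$ be a graph with at least one edge. Its \emph{realization space} $\RS(G)$ is the set of all injective maps $p:V\to\R^3$ such that
\[
  \|p_v-p_w\|=1 \ \text{ if } vw\in E, \qquad \|p_v-p_w\|<1 \ \text{ if } vw\notin E .
\]
\end{definition}

Thus $G$ is a diameter graph in $\R^3$ if and only if $\RS(G)\ne\emptyset$. We need a second model, which keeps the two roles of a point, as a vertex and as a center, apart.

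\begin{definition}[Bipartite realization space]
Let $\Gamma$ be a bipartite graph with color classes $V^+$ and $V^-$, each of size at least $2$. Then $\BS(\Gamma)$ is the set of all maps $p:V^+\cup V^-\to\R^3$ that are injective on each color class and satisfy, for all $v\in V^+$ and $a\in V^-$,
\[
  \|p_v-p_a\|=1 \ \text{ if $va$ is an edge}, \qquad \|p_v-p_a\|<1 \ \text{ otherwise}.
\]
\end{definition}

The \emph{double cover} $\wt G$ of a graph $G$ has vertices $v^+,v^-$ for $v\in V$, and edges $v^+w^-,w^+v^-$ for $vw\in E$. We identify $\RS(G)$ with the set of those $p\in\BS(\wt G)$ that satisfy $p_{v^+}=p_{v^-}$ for all $v$. In this way, statements about $\BS$ apply to $\RS$ as well.

\subsection{Convexity at a vertex}

Let $p\in\BS(\Gamma)$, let $a\in N(v)$, and let $x$ have the same color as $v$. Expanding the inequality $\|p_a-p_x\|^2\le\|p_a-p_v\|^2$ gives
\begin{equation}\label{eq:basic}
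  \ip{p_a-p_v}{p_x-p_v}\ \ge\ \tfrac12\|p_x-p_v\|^2,
  \qquad\text{with equality if and only if } x\in N(a).
\end{equation}
Let $C_v$ be the convex cone spanned by the unit vectors $p_a-p_v$ for $a\in N(v)$.

\begin{lemma}[cf.\ Swanepoel \cite{Swanepoel}]\label{lem:convex}
The cone $C_v$ is pointed, and each $a\in N(v)$ of degree at least $2$ spans an extreme ray of it. In particular, the vectors $p_a-p_v$ for at most three such neighbors are linearly independent.
\end{lemma}

\begin{proof}
Assume $p_v=0$. By \eqref{eq:basic}, any $x\ne v$ of the same color gives a linear function that is positive on all generators, so $C_v$ is pointed. Suppose that $p_b=\sum_{a\ne b}\lambda_ap_a$ with $\lambda_a\ge0$, where all indices are neighbors of $v$. These are distinct unit vectors, so $\sum\lambda_a>1$. Hence $\ip{p_b}{p_x}>\frac12\|p_x\|^2$ for all $x\ne v$ of the same color, and $v$ is the only neighbor of $b$. Finally, up to three distinct extreme rays of a pointed cone are always linearly independent.
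\end{proof}

For distinct $a,b\in N(v)$, the vectors $p_a-p_v$ and $p_b-p_v$ are neither equal nor opposite. Thus $S_{ab}:=S(p_a)\cap S(p_b)$ is a circle through $p_v$. We orient it by the tangent vectors
\[
  \nu_{ab}(u):=(p_a-u)\times(p_b-u),\qquad u\in S_{ab}.
\]
This is the positive rotation around the axis from $p_a$ to $p_b$. So three points $u_1,u_2,u_3$ lie on $S_{ab}$ in this cyclic order if and only if $\det(u_1-p_a,u_2-p_a,u_3-p_a)>0$. Note that $\nu_{ba}=-\nu_{ab}$.

\begin{lemma}\label{lem:tangent}
Let $a,b\in N(v)$ be distinct, and let $x\in N(a)\setminus\{v\}$. Then
\[
  \det\big(p_v-p_a,\ \nu_{ab}(p_v),\ p_x-p_a\big)>0 .
\]
\end{lemma}

\begin{proof}
Assume $p_v=0$, and let $\gamma:=\ip{p_a}{p_b}<1$. The determinant equals
\[
  -\ip{p_a\times(p_a\times p_b)}{p_x}=\ip{p_b}{p_x}-\gamma\ip{p_a}{p_x}.
\]
By \eqref{eq:basic} we have $\ip{p_b}{p_x}\ge\frac12\|p_x\|^2=\ip{p_a}{p_x}$. So this is at least $\frac12(1-\gamma)\|p_x\|^2>0$.
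\end{proof}

\subsection{Embeddings}

A \emph{plane} graph is a graph embedded into the oriented sphere $\Sph$. In a plane bipartite graph we order the neighbors of $v$ \emph{counterclockwise if $v\in V^+$ and clockwise if $v\in V^-$}, and we write $\pi_v(a)$ for the successor of $a$ in this cyclic order. If $b=\pi_v(a)$, then the face that fills the angle from $a$ to $b$ at $v$ has the consecutive vertices
\begin{equation}\label{eq:face}
  \pi_b^{-1}(v),\quad b,\quad v,\quad a,\quad \pi_a(v).
\end{equation}
Exchanging the colors and reflecting the sphere preserves all cyclic orders, so the two colors play symmetric roles.

\begin{definition}[Oriented realizations]
Let $\Gamma$ be a plane bipartite graph of minimum degree at least $2$. We call $p\in\BS(\Gamma)$ \emph{oriented} if $[v,a,b,c]>0$ whenever $a,b,c$ are three neighbors of $v$ in this cyclic order. The oriented realizations form an open subset $\Bor(\Gamma)$ of $\BS(\Gamma)$.
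\end{definition}

The next proposition is the construction from \cite{Swanepoel}; see also \cite{PP}. We include a proof because we need the bipartite version and the cyclic orders.

\begin{proposition}\label{prop:planar}
Let $\Gamma$ be a bipartite graph of minimum degree at least $2$, and let $p\in\BS(\Gamma)$. Then $\Gamma$ has an embedding into $\Sph$ for which $p$ is oriented. If $\Gamma=\wt G$ and $p\in\RS(G)$, then the embedding can be chosen such that the antipodal map preserves it and exchanges $v^+$ with $v^-$ for all $v$.
\end{proposition}

\begin{proof}
Put $R_v:=\Sph\cap C_v$ for $v\in V^+$ and $R_a:=\Sph\cap(-C_a)$ for $a\in V^-$. By Lemma~\ref{lem:convex}, these are convex spherical polygons or arcs, whose corners correspond to the incident edges. The edge $va$ gives the common corner $p_a-p_v$ of $R_v$ and $R_a$. We claim that there are no other intersections.

A unit vector $u\in C_v$ is a non-negative combination of the generators with coefficient sum at least $1$. So \eqref{eq:basic} yields
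\begin{equation}\label{eq:cone}
  \ip{u}{p_x-p_v}\ \ge\ \tfrac12\|p_x-p_v\|^2
\end{equation}
for all $x$ of the same color as $v$. If also $u\in C_x$, then adding \eqref{eq:cone} to the same inequality with $v$ and $x$ exchanged gives $x=v$.

Now let $u\in R_v\cap R_a$ with $v\in V^+$ and $a\in V^-$, and put $q:=p_v+u$. By \eqref{eq:cone}, $\|q-p_x\|\le1$ for all $x\in V^+$. For $x\in N(a)$ this says that $\ip{p_x-p_a}{q-p_a}\ge\frac12\|q-p_a\|^2$. Since $-u$ is a unit vector in $C_a$, we get
\[
  \tfrac12\|q-p_a\|^2\ \le\ \ip{-u}{q-p_a}\ =\ \ip{u}{p_a-p_v}-1\ \le\ 0 .
\]
So $u=p_a-p_v$, and $va$ is an edge. This proves the claim.

Place each vertex in the relative interior of its polygon, and join it to the corners by geodesic arcs. This embeds $\Gamma$. Three corners of a polygon are in counterclockwise order if and only if their determinant is positive. The sign in the definition of $R_a$ reverses the determinants, so $p$ is oriented. If $p\in\RS(G)$, then $R_{v^-}=-R_{v^+}$, and we place the vertices symmetrically.
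\end{proof}

\begin{definition}[Parity embedding]
An embedding of a graph into $\RP$ is a \emph{parity embedding} if the non-contractible cycles are exactly the odd ones.
\end{definition}

Equivalently, the preimage of $G$ in $\Sph$ is the double cover $\wt G$. A bipartite planar graph with $N\ge3$ vertices has at most $2N-4$ edges. So if $G$ has a parity embedding, then
\begin{equation}\label{eq:sparse}
  \text{every subgraph of $G$ with $k\ge2$ vertices has at most $2k-2$ edges.}
\end{equation}

\begin{corollary}[Swanepoel \cite{Swanepoel}, Perlstein \& Pinchasi \cite{PP}]\label{cor:necessary}
Every diameter graph in $\R^3$ has a parity embedding.
\end{corollary}

\begin{proof}
Delete vertices of degree at most $1$ as long as possible. If anything remains, embed it by Proposition~\ref{prop:planar} and pass to the quotient by the antipodal map. Then put the deleted vertices back in reverse order, which creates no cycles.
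\end{proof}

\section{The Jacobian of a Diameter Graph}\label{sec:jacobian}

We follow the set-up and the terminology of \cite[Section~3]{RSZ}.

\begin{definition}[The characteristic map]
The \emph{characteristic map} of a graph $G=(V,E)$ is
\[
  \Phi_G:(\R^3)^V\to\R^E,\qquad p\mapsto\big(\|p_v-p_w\|^2-1\big)_{vw\in E}.
\]
\end{definition}

The space $\RS(G)$ is open in $\Phi_G^{-1}(0)$, so the ``natural guess'' for its dimension is $3|V|-|E|$. In $\R^3$ this guess is always correct.

\begin{theorem}[The Rank Theorem]\label{thm:rank}
At every point of $\RS(G)$, the Jacobian of $\Phi_G$ has rank $|E|$. Hence $\RS(G)$ is empty or a smooth manifold of dimension $3|V|-|E|$.
\end{theorem}

\begin{proof}
Let $p\in\RS(G)$. By Corollary~\ref{cor:necessary} and \eqref{eq:sparse}, every non-empty subgraph of $G$ has a vertex of degree at most $3$. So we can order $V$ as follows. The vertices of degree at most $1$ in $G$ come first. After that we repeatedly append a vertex that has at most three neighbors among the vertices not yet listed.

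For each $v$, the vectors $p_v-p_w$ for the later neighbors $w$ of $v$ are linearly independent. This is clear if $v$ has degree at most $1$. Otherwise there are at most three later neighbors, all of degree at least $2$ in $G$, and Lemma~\ref{lem:convex} applies.

The row of the Jacobian for the edge $vw$ contains $2(p_v-p_w)$ in the three columns of $v$, its negative in the three columns of $w$, and zeros elsewhere. Group the rows by the earlier endpoint of the edge. The matrix is then block upper triangular, and we have just seen that each diagonal block has independent rows. So the rank is $|E|$, and the implicit function theorem gives the second statement.
\end{proof}

\begin{corollary}[Subgraphs]\label{cor:subgraphs}
Let $G$ be a diameter graph in $\R^3$, and let $H$ be a subgraph with at least one edge. Then $H$ is a diameter graph in $\R^3$.
\end{corollary}

\begin{proof}
Let $p\in\RS(G)$. Since $\Phi_G$ is a submersion at $p$, for small $\varepsilon>0$ there is a $q$ close to $p$ such that $\Phi_G(q)$ is $0$ on the edges of $H$ and $-\varepsilon$ on the other edges of $G$. Injectivity and the strict inequalities persist. Now restrict $q$ to the vertices of $H$.
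\end{proof}

\section{Applications of the Rank Theorem}\label{sec:apps}

\subsection{Quadrangulations}

A \emph{quadrangulation} of $\Sph$ or $\RP$ is an embedded graph all of whose faces are discs bounded by $4$-cycles. It is connected and has minimum degree at least $2$. An \emph{odd quadrangulation} is a non-bipartite quadrangulation $Q$ of $\RP$. If it has $n$ vertices, then it has $2n-2$ edges by Euler's formula. In particular, $n=4$ forces $Q=K_4$.

Since the faces of $Q$ have even length, the parity of a cycle depends only on its class in $H_1(\RP;\Z/2)=\Z/2$. Since some cycle is odd, the embedding is a parity embedding. So it lifts to a plane quadrangulation $\wt Q$, for which we fix one of the two colorings. The antipodal map exchanges the colors and reverses the orientation. Hence $\pi_{v^+}$ and $\pi_{v^-}$ induce the same cyclic order $\pi_v$ on $N(v)$. We put
\[
  \Ror(Q):=\RS(Q)\cap\Bor(\wt Q).
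\]
By \eqref{eq:face}, the boundary of a face of a plane or odd quadrangulation can be written as $v\,a\,w\,b$, starting at any corner $v$, in such a way that
\begin{equation}\label{eq:quad}
  \pi_v(a)=b,\qquad \pi_w(b)=a,\qquad \pi_a(v)=w,\qquad \pi_b(w)=v .
\end{equation}
We then denote the face by $(v,w;a,b)$.

A face $(v,w;a,b)$ of an odd quadrangulation $Q$ is \emph{collapsible} if $v$ and $w$ are not adjacent and have no common neighbors besides $a$ and $b$. In this case no other face contains both $v$ and $w$, because it would have the same boundary, and the two faces would form a sphere. So we can collapse the face to a path $a\,s\,b$, merging $v$ and $w$ into one vertex $s$, and obtain a quadrangulation $Q'$ of $\RP$. It is odd, since it is a homomorphic image of $Q$.

The following lemma is a part of the classification of irreducible quadrangulations of $\RP$.

\begin{lemma}[Negami \& Nakamoto \cite{NN}]\label{lem:collapse}
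Every odd quadrangulation $Q\ne K_4$ has a collapsible face.
\end{lemma}

\begin{proof}
If $v$ has degree $2$, then any face $(v,w;a,b)$ is collapsible. So let all degrees be at least $3$. There is a vertex $v$ of degree $3$. Let its faces have the boundaries $v\,a\,x\,b$, $v\,b\,y\,c$ and $v\,c\,z\,a$. The vertices $x,y,z$ are distinct, since for instance $x=y$ would force $b$ to have degree $2$.

We can merge $v$ with $x$ unless $x$ is equal or adjacent to $c$. So we may assume that each of the pairs $(x,c)$, $(y,a)$, $(z,b)$ is equal or adjacent. If two of them are adjacent, say the first two, then $v^+,x^+,y^+$ and $a^-,b^-,c^-$ span a $K_{3,3}$ in the plane graph $\wt Q$. Thus two of the pairs are equal, say $x=c$ and $y=a$. Then $v,a,b,c$ span a $K_4$. If $z$ is adjacent to $b$, then $v,a,b,c,z$ are five vertices that span nine edges, contradicting \eqref{eq:sparse}. So $z=b$. Now the three faces at $v$ cover each edge of the $K_4$ twice. They form a closed surface, and $Q=K_4$.
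\end{proof}

\subsection{Splitting a vertex}

We now undo a collapse geometrically. This is in the spirit of Whiteley's vertex splitting for frameworks \cite{Whiteley}, but here we also have to control inequalities and cyclic orders.

\begin{theorem}\label{thm:quad}
For every odd quadrangulation $Q$, the space $\Ror(Q)$ is non-empty.
\end{theorem}

\begin{proof}
We use induction on the number of vertices. Let $Q=K_4$, with a face $(v,w;a,b)$. By \eqref{eq:quad}, the determinants that have to be positive are $[v,a,b,w]$, $[w,b,a,v]$, $[a,v,w,b]$ and $[b,w,v,a]$. They differ by even permutations, so they are equal. Thus a regular tetrahedron or its mirror image will do.

Otherwise, let $Q'$ arise by collapsing $(v,w;a,b)$, and let $p\in\Ror(Q')$. By \eqref{eq:quad}, the cyclic orders at $v$, at $w$ and at the merged vertex $s$ have the form
\[
  (a,b,d_1,\dots,d_l),\qquad (b,a,c_1,\dots,c_k),\qquad (a,c_1,\dots,c_k,b,d_1,\dots,d_l),
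\]
with $k,l\ge0$. Assume $p_s=0$, and let $\nu:=\nu_{ab}(p_s)=p_a\times p_b$. As $p$ is oriented,
\begin{equation}\label{eq:sides}
  \ip{\nu}{p_{c_i}}<0<\ip{\nu}{p_{d_j}}\qquad\text{for all } i,j .
\end{equation}

\emph{The equations.} Let $q$ be a placement of the vertices of $Q'$ close to $p$, and let $t\in\R$. Put $q_v:=q_s$, and let $q_w$ be the image of $q_s$ under the rotation by the angle $t$ around the axis from $q_a$ to $q_b$. The edges of $Q$ other than $wa$ and $wb$ correspond bijectively to the edges of $Q'$. Requiring them to have length $1$ gives a smooth system of equations $\Psi(q,t)=0$ with $\Psi(\cdot,0)=\Phi_{Q'}$. By Theorem~\ref{thm:rank} and the implicit function theorem, it has a smooth curve of solutions $q=q(t)$ with $q(0)=p$. The edges $wa$ and $wb$ have length $1$ as well, since they are rotated copies of $va$ and $vb$. For some constant $\lambda>0$ we have
\[
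  q_w-q_v=t\lambda\nu+O(t^2).
\]
We claim that these points form an element of $\Ror(Q)$ for all small $t>0$.

\emph{The inequalities.} We have $0<\|q_w-q_v\|<1$. By continuity, the only other non-edges that need attention are $vc_i$ and $wd_j$. For $c=c_i$ and $d=d_j$ we get
\begin{align*}
  \|q_c-q_v\|^2-1&=\|q_c-q_v\|^2-\|q_c-q_w\|^2=\phantom{-}2t\lambda\ip{\nu}{p_c}+O(t^2),\\
  \|q_d-q_w\|^2-1&=\|q_d-q_w\|^2-\|q_d-q_v\|^2=-2t\lambda\ip{\nu}{p_d}+O(t^2).
\end{align*}
Both are negative by \eqref{eq:sides}.

\emph{The cyclic orders.} Each required determinant that does not involve both $v$ and $w$ tends to a positive determinant of $p$. By \eqref{eq:quad}, the remaining ones are $[a,v,w,x]$ for $x\in N(a)\setminus\{v,w\}$ and $[b,w,v,y]$ for $y\in N(b)\setminus\{v,w\}$. They are
\begin{align*}
  [a,v,w,x]&=t\lambda\det\big(p_s-p_a,\ \nu_{ab}(p_s),\ p_x-p_a\big)+O(t^2),\\
  [b,w,v,y]&=t\lambda\det\big(p_s-p_b,\ \nu_{ba}(p_s),\ p_y-p_b\big)+O(t^2),
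\end{align*}
and both are positive by Lemma~\ref{lem:tangent}.
\end{proof}

\subsection{The characterization}

\begin{lemma}\label{lem:complete}
Every graph $G$ with a parity embedding is a subgraph of an odd quadrangulation.
\end{lemma}

\begin{proof}
Add edges, allowing loops and parallel edges for the moment, until all faces are open discs. On the resulting graph, represent the non-zero class of $H^1(\RP;\Z/2)$ by a function $\omega$ from the edges to $\Z/2$. On $G$ it is cohomologous to the constant function $1$. After adding a coboundary we may thus assume that $\omega=1$ on $G$. Subdivide each new edge $e$ into a path of length $3$ if $\omega(e)=1$, and of length $4$ otherwise. This gives a parity embedding of a simple graph that contains $G$. Its faces are discs, so it has a non-contractible cycle and is not bipartite.

The boundary walk $v_1\cdots v_m$ of a face is contractible, so $m$ is even, and $m\ge4$ as the graph is simple and has a cycle. Insert a new cycle $u_1\cdots u_m$ into the face and add the edges $u_iv_i$. Inside this cycle, add one more vertex and join it to $u_2,u_4,\dots,u_m$. Doing this in every face yields a simple graph whose faces are bounded by $4$-cycles.
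\end{proof}

\begin{theorem}[Diameter graphs in $\R^3$]\label{thm:main}
A graph $G=(V,E)$ with at least one edge is the diameter graph of a set of $|V|$ points in $\R^3$ if and only if it has a parity embedding into the projective plane. In this case $\RS(G)$ is a smooth manifold of dimension $3|V|-|E|$.
\end{theorem}

\begin{proof}
The condition is necessary by Corollary~\ref{cor:necessary}. It is sufficient by Lemma~\ref{lem:complete}, Theorem~\ref{thm:quad} and Corollary~\ref{cor:subgraphs}. The last statement is Theorem~\ref{thm:rank}.
\end{proof}

In particular, a bipartite graph with at least one edge is a diameter graph in $\R^3$ if and only if it is planar.

\begin{corollary}[The extremal graphs for V\'azsonyi's problem]\label{cor:extremal}
A graph with $n\ge4$ vertices and $2n-2$ edges is a diameter graph in $\R^3$ if and only if it can be embedded as an odd quadrangulation.
\end{corollary}

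\begin{proof}
One direction is Theorem~\ref{thm:quad}. For the other, lift a parity embedding. This gives a plane bipartite graph with $N=2n$ vertices and $2N-4$ edges, which is a quadrangulation by Euler's formula. The antipodal map fixes no face, by Brouwer's theorem. A boundary $v^+a^-w^+b^-$ projects to a $4$-cycle, as there are no loops. Finally, a graph with a connected double cover is not bipartite.
\end{proof}

\begin{remark}
A \emph{generalized thrackle} is a drawing of a graph in the plane in which any two edges meet an odd number of times, where a common endpoint counts. By Lov\'asz, Pach \& Szegedy \cite{LPS} in the bipartite case and Cairns \& Nikolayevsky \cite{CN} otherwise, a connected graph has such a drawing if and only if it has a parity embedding. So the connected diameter graphs in $\R^3$ are exactly the connected graphs with at least one edge that can be drawn as generalized thrackles.
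\end{remark}

\section{Ball Polyhedra and Isotopy}\label{sec:isotopy}

\subsection{Vertices and edges}

In the next two lemmas, $H$ is a connected plane bipartite graph all of whose faces are bounded by cycles, $p\in\Bor(H)$, and
\[
  K(p):=\bigcap_{a\in V^-}B(p_a).
\]
By ``the spheres'' we mean the $S(p_a)$ for $a\in V^-$.

\begin{lemma}\label{lem:newpoint}
Let $u\in K(p)\setminus p(V^+)$, and assume that $A:=\{a\in V^-: u\in S(p_a)\}$ has at least two elements. Then $A$ lies on the boundary of a face of $H$ with the following property: If we insert a new vertex into this face and join it to $A$, then $(p,u)$ is an oriented realization of the resulting plane graph.
\end{lemma}

\begin{proof}
The pair $(p,u)$ realizes the abstract graph obtained from $H$ by adding to $V^+$ a vertex with neighborhood $A$. Embed this graph by Proposition~\ref{prop:planar}. The induced embedding of $H$ has the given cyclic orders, since both are determined by $p$. As $H$ is connected, it has the given faces, and the new vertex lies in one of them.
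\end{proof}

\begin{lemma}[Following an edge]\label{lem:follow}
Let $v\in V^+$, $a\in N(v)$ and $b=\pi_v(a)$. There is an open arc $J\subset S_{ab}\cap K(p)$, leaving $p_v$ in the positive direction, which avoids $p(V^+)$ and all spheres other than $S(p_a)$ and $S(p_b)$, and whose endpoint $z$ satisfies one of the following.
\begin{compactenum}[\rm(i)]
\item $z=p_w$, where $w=\pi_a(v)=\pi_b^{-1}(v)$.
\item $z\in K(p)\setminus p(V^+)$, and $z$ lies on at least three spheres.
\end{compactenum}
For $u\in J$, the face in Lemma~\ref{lem:newpoint} is the one that fills the angle from $a$ to $b$ at $v$.
\end{lemma}

\begin{proof}
For $c\in N(v)\setminus\{a,b\}$ we have $\ip{\nu_{ab}(p_v)}{p_c-p_v}=[v,a,b,c]>0$. So if we leave $p_v$ along $S_{ab}$, then we are at first in the interior of all the balls $B(p_c)$ with $c\in V^-\setminus\{a,b\}$. Let $z$ be the first subsequent point that lies on a third sphere or in $p(V^+)$, which happens after a full turn at the latest. Let $J$ be the open arc from $p_v$ to $z$. Its closure lies in $K(p)$.

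For all $u\in J$, the pairs $(p,u)$ realize the same abstract graph. The determinants that define their cyclic orders do not vanish, by Lemma~\ref{lem:convex}, so these orders do not depend on $u$. For $u$ close to $p_v$, Lemma~\ref{lem:tangent} shows that the new vertex comes directly after $v$ around $a$. With $a$ and $b$ exchanged, it shows that the new vertex comes directly before $v$ around $b$. By \eqref{eq:face}, this proves the last statement.

If $z\notin p(V^+)$, then we are in case (ii). Otherwise $z=p_w$ for a common neighbor $w$ of $a$ and $b$. Apply Lemma~\ref{lem:tangent} at $w$, for $u\in J$ shortly before $z$. It shows that the new vertex comes directly before $w$ around $a$, and directly after $w$ around $b$. This gives (i).
\end{proof}

\subsection{Two local moves}

The homeomorphisms in the next two propositions commute with the action of $\SE$. Both propositions hold with the colors exchanged as well.

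\begin{proposition}[Vertices of degree 2]\label{prop:deg2}
Let $(v,w;a,b)$ be a face of a plane quadrangulation $\Gamma$, with $v,w\in V^+$. Let $\Gamma'$ arise by inserting into this face a vertex $s$ with neighbors $a$ and $b$. Then $(p,p_s)\in\Bor(\Gamma')$ if and only if $p\in\Bor(\Gamma)$ and $p_s$ lies on the open arc of $S_{ab}$ from $p_v$ to $p_w$. In particular, $\Bor(\Gamma')\cong\Bor(\Gamma)\times(0,1)$.
\end{proposition}

\begin{proof}
If $(p,p_s)$ is oriented, then so is $p$, and $[a,v,s,w]>0$ places $p_s$ on that arc. Conversely, let $p\in\Bor(\Gamma)$ and apply Lemma~\ref{lem:follow}. Case (ii) is excluded by Lemma~\ref{lem:newpoint}, since no face has three vertices in $V^-$. So $J$ is the arc from $p_v$ to $p_w$, and each of its points extends $p$ to an element of $\Bor(\Gamma')$. The homeomorphism records the ratio in which $p_s$ divides the arc.
\end{proof}

\begin{proposition}[Vertices of degree 3]\label{prop:deg3}
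Let $H$ be a connected plane bipartite graph in which one face is bounded by a $6$-cycle and all others by $4$-cycles. Let $\Gamma'$ arise by inserting into the hexagon a vertex $s$ that is joined to its three corners in $V^-$. Then the restriction $\Bor(\Gamma')\to\Bor(H)$ is a homeomorphism.
\end{proposition}

\begin{proof}
Let $p\in\Bor(H)$. Apply Lemma~\ref{lem:follow} to the angle of the hexagon at a corner $v\in V^+$. By \eqref{eq:face}, $\pi_a(v)$ and $\pi_b^{-1}(v)$ are the other two corners in $V^+$. They are distinct, so we are in case (ii). The hexagon is the only face with three vertices in $V^-$, so Lemma~\ref{lem:newpoint} gives $(p,z)\in\Bor(\Gamma')$.

By Lemma~\ref{lem:convex}, the point $z$ and the centers of the three spheres are affinely independent. So these spheres meet transversally in exactly two points, which are mirror images in the plane of the centers. Only one of them gives the prescribed cyclic order at $s$. Thus the extension is unique and depends continuously on $p$.
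\end{proof}

Let $\Gamma$ be a plane quadrangulation of minimum degree $3$, and let $s$ be a vertex of degree $3$. As in the proof of Lemma~\ref{lem:collapse}, the three vertices opposite to $s$ in its faces are distinct. So deleting $s$ creates a face bounded by a $6$-cycle. Inserting a vertex of the other color into it gives a plane quadrangulation $\Gamma'$, and we call this a \emph{flip}. By two applications of Proposition~\ref{prop:deg3}, $\Bor(\Gamma)\cong\Bor(\Gamma')$.

Flips are the $\Delta Y$-moves of Steinitz \cite{SR}. We use his reduction in the form proved by de~Graaf \& Schrijver \cite{dGS}: \emph{Every system of closed curves in general position on a surface can be made minimally crossing by isotopies and by moves that remove an empty monogon, remove an empty digon, or pass a strand over the opposite crossing of an empty triangle.}

\begin{theorem}\label{thm:ball}
Let $\Gamma$ be a plane quadrangulation with $N$ vertices. Then $\Bor(\Gamma)/\SE$ is homeomorphic to $\R^{N-2}$.
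\end{theorem}

\begin{proof}
If $N=4$, then $\Gamma$ is a cycle $v\,a\,w\,b$. Up to $\SE$, a realization is given by the distance $\|p_a-p_b\|\in(0,2)$ and the angle in $(0,2\pi)$ from $p_v$ to $p_w$ on $S_{ab}$.

Let $N\ge5$. The dual graph of $\Gamma$ is $4$-regular, and we view it as a system of closed curves. Its regions correspond to the vertices of $\Gamma$, and a triangle move corresponds to a flip. On the sphere, a minimally crossing system has no crossings. As long as all degrees are at least $3$, there are no empty monogons or digons, so only flips are available. Hence a finite, possibly empty, sequence of flips leads to a quadrangulation with a vertex of degree $2$. As $N\ge5$, deleting this vertex leaves a quadrangulation. The claim follows from Proposition~\ref{prop:deg2} by induction.
\end{proof}

\subsection{The isotopy theorem}

We use the following theorem of P.~A.~Smith; see \cite[Section~III.7]{Bredon}. \emph{The fixed point set of a continuous involution of $\R^m$ has the \v{C}ech cohomology of a point with coefficients in $\Z/2$.} In particular, it is connected.

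\begin{theorem}[The Isotopy Theorem]\label{thm:isotopy}
Let $Q$ be an odd quadrangulation with $n$ vertices. Then $\Ror(Q)/\SE$ is a non-empty connected smooth manifold of dimension $n-4$, and it has the mod~$2$ homology of a point.
\end{theorem}

\begin{proof}
Every element of $\Bor(\wt Q)$ contains three non-collinear points, so $\SE$ acts freely and properly. By Theorems~\ref{thm:rank} and~\ref{thm:quad}, $\Ror(Q)/\SE$ is a non-empty manifold of dimension $3n-(2n-2)-6=n-4$.

Exchanging $p_{v^+}$ with $p_{v^-}$ for all $v$ is an involution $\iota$ of $\Bor(\wt Q)$, and it commutes with $\SE$. So it acts on $\Bor(\wt Q)/\SE$, which is homeomorphic to $\R^{2n-2}$ by Theorem~\ref{thm:ball}. Let $F$ be the fixed point set in this quotient. By Smith's theorem it suffices to show that $F=\Ror(Q)/\SE$.

If $p$ represents a point of $F$, then $\iota p=gp$ for a unique $g\in\SE$. This $g$ depends continuously on $p$ and satisfies $g^2=\mathrm{id}$. So it is the identity or a half-turn, and the trace of its linear part is $3$ or $-1$, respectively. Changing the representative conjugates $g$. Thus the trace is a continuous function on the connected space $F$, and it is constant. It equals $3$ exactly at the points of $\Ror(Q)/\SE$, and such points exist.
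\end{proof}

\subsection{Reuleaux polyhedra}

Let $P$ be a $3$-polytope with $f_0$ vertices, $f_1$ edges and $f_2$ facets. Let $\Gamma_P$ be its vertex-facet incidence graph, with the vertices as $V^+$ and the facets as $V^-$. It is a plane quadrangulation with one face for each edge of $P$. Two vertices that lie on two common facets span an edge, so every $4$-cycle of $\Gamma_P$ bounds a face.

\begin{definition}[Ball polyhedra and Reuleaux polyhedra; cf.\ \cite{BLNP,KMP,MR}]
A \emph{ball polyhedron of type $P$} is an intersection $K$ of distinct unit balls $B(p_a)$, indexed by the facets of $P$, with the following two properties.
\begin{compactenum}[(i)]
\item The points of $K$ on at least three of the spheres are distinct points $p_v$, indexed by the vertices of $P$, and $p_v\in S(p_a)$ if and only if $v\in a$.
\item The points of $K$ on exactly two of the spheres form open arcs, one for each edge $vw=a\cap b$ of $P$, which joins $p_v$ to $p_w$ on $S(p_a)\cap S(p_b)$.
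\end{compactenum}
If $\tau$ is a strong involution of $P$ and $p_{\tau(v)}=p_v$ for all $v$, then $K$ is a \emph{Reuleaux polyhedron of type $(P,\tau)$}.
\end{definition}

These objects are labeled, and congruences are required to respect the labels.

\begin{proposition}\label{prop:ballpoly}
The ball polyhedra of type $P$ are exactly the sets $K(p)$ for $p\in\BS(\Gamma_P)$. For each such $p$, exactly one of $p$ and its mirror image is oriented.
\end{proposition}

\begin{proof}
By (i), the vertices and centers of a ball polyhedron form an element of $\BS(\Gamma_P)$. Conversely, let $p\in\BS(\Gamma_P)$. By Euler's formula, the embedding from Proposition~\ref{prop:planar} is a quadrangulation with $f_1$ faces. They are bounded by distinct $4$-cycles, and $\Gamma_P$ has only $f_1$ of these. So this embedding is the given one or its mirror image. This proves the second statement, and we may assume that $p$ is oriented.

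All degrees in $\Gamma_P$ are at least $3$, and by Lemma~\ref{lem:newpoint} no point of $K(p)\setminus p(V^+)$ lies on three spheres. This gives (i). By Lemma~\ref{lem:newpoint} and Proposition~\ref{prop:deg2}, the points on exactly two spheres are those on the open arcs that belong to the faces of $\Gamma_P$. This gives (ii).
\end{proof}

Since $f_0+f_2-2=f_1$, Theorem~\ref{thm:ball} now strengthens the existence theorem of \cite{ALN}.

\begin{corollary}[Ball polyhedra]\label{cor:ballpoly}
For every $3$-polytope $P$, the space of ball polyhedra of type $P$ modulo congruence is homeomorphic to $\R^{f_1}$. \qed
\end{corollary}

\begin{theorem}[Reuleaux polyhedra]\label{thm:reuleaux}
Let $P$ be a $3$-polytope with a strong involution $\tau$. Then there is a Reuleaux polyhedron of type $(P,\tau)$. Modulo congruence, these polyhedra form a connected smooth manifold of dimension $f_0-4$ with the mod~$2$ homology of a point.
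\end{theorem}

\begin{proof}
Let $Q$ be the graph on the vertices of $P$ in which $v$ and $w$ are adjacent if $v\in\tau(w)$. This is a simple graph, and $v^+\mapsto v$, $v^-\mapsto\tau(v)$ identifies $\wt Q$ with $\Gamma_P$.

The automorphism $v^+\leftrightarrow v^-$ permutes the $4$-cycles of $\Gamma_P$, and hence its faces. It fixes no vertex. An invariant edge or face would contain an edge $v^+v^-$, which does not exist. So the automorphism extends to an involution of the sphere without fixed points. The quotient is a closed surface of Euler characteristic $1$, that is, a projective plane, and $Q$ is a quadrangulation of it. It is odd because $\wt Q$ is connected.

By Proposition~\ref{prop:ballpoly}, the Reuleaux polyhedra of type $(P,\tau)$ correspond to the points of $\RS(Q)$, and their congruence classes to the points of $\Ror(Q)/\SE$. Now Theorems~\ref{thm:quad} and~\ref{thm:isotopy} apply.
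\end{proof}

\section{Negative Results in Dimension Four}\label{sec:negative}

Both steps of Section~\ref{sec:jacobian} fail in $\R^4$, as the classical construction of Lenz shows.

\begin{example}
Take two circles of radius $1/\sqrt2$ around the origin in orthogonal planes of $\R^4$, and choose $m$ points on a short arc of each. The diameter graph is $K_{m,m}$. The natural guess for the dimension of its realization space is $8m-m^2$, which is negative for $m\ge9$. So the Jacobian does not have full rank.
\end{example}

\begin{example}
Suppose that $K_{m,m}$ minus a perfect matching is the diameter graph of points $p_1,\dots,p_m$ and $q_1,\dots,q_m$ in $\R^4$, with diameter $1$, where the pairs $p_iq_i$ are the missing edges. The matrix with entries
\[
  1-\|p_i-q_j\|^2=(1-\|p_i\|^2)-\|q_j\|^2+2\ip{p_i}{q_j}
\]
is diagonal and non-singular, and it has rank at most $6$. Hence $m\le6$. So the diameter graphs in $\R^4$ are not closed under taking subgraphs.
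\end{example}

\begin{small}
\begin{thebibliography}{99}\itemsep0pt

\bibitem{ALN} S.~M.~Almohammad, Z.~L\'angi and M.~Nasz\'odi, An analogue of a theorem of Steinitz for ball polyhedra in $\R^3$, \emph{Aequationes Math.} 96 (2022).

\bibitem{BLNP} K.~Bezdek, Z.~L\'angi, M.~Nasz\'odi and P.~Papez, Ball-polyhedra, \emph{Discrete Comput. Geom.} 38 (2007).

\bibitem{BDH} A.~Borisov, M.~Dickinson and S.~Hastings, A congruence problem for polyhedra, \emph{Amer. Math. Monthly} 117 (2010).

\bibitem{BMPR} J.~Bracho, L.~Montejano, E.~Pauli and J.~L.~Ram\'irez Alfons\'in, Strongly involutive self-dual polyhedra, \emph{Ars Math. Contemp.} 20 (2021).

\bibitem{Bredon} G.~E.~Bredon, \emph{Introduction to Compact Transformation Groups}, Academic Press, 1972.

\bibitem{CN} G.~Cairns and Y.~Nikolayevsky, Generalized thrackle drawings of non-bipartite graphs, \emph{Discrete Comput. Geom.} 41 (2009).

\bibitem{Erdos} P.~Erd\H{o}s, On sets of distances of $n$ points, \emph{Amer. Math. Monthly} 53 (1946).

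\bibitem{dGS} M.~de~Graaf and A.~Schrijver, Making curves minimally crossing by Reidemeister moves, \emph{J. Combin. Theory Ser.~B} 70 (1997).

\bibitem{Gruenbaum} B.~Gr\"unbaum, A proof of V\'azsonyi's conjecture, \emph{Bull. Res. Council Israel Sect.~A} 6 (1956).

\bibitem{Heppes} A.~Heppes, Beweis einer Vermutung von A.~V\'azsonyi, \emph{Acta Math. Acad. Sci. Hungar.} 7 (1956).

\bibitem{HP} H.~Hopf and E.~Pannwitz, Aufgabe Nr.~167, \emph{Jahresber. Deutsch. Math.-Verein.} 43 (1934).

\bibitem{KMP} Y.~S.~Kupitz, H.~Martini and M.~A.~Perles, Ball polytopes and the V\'azsonyi problem, \emph{Acta Math. Hungar.} 126 (2010).

\bibitem{LPS} L.~Lov\'asz, J.~Pach and M.~Szegedy, On Conway's thrackle conjecture, \emph{Discrete Comput. Geom.} 18 (1997).

\bibitem{MPRR} L.~Montejano, E.~Pauli, M.~Raggi and E.~Rold\'an-Pensado, The graphs behind Reuleaux polyhedra, \emph{Discrete Comput. Geom.} 64 (2020).

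\bibitem{MR} L.~Montejano and E.~Rold\'an-Pensado, Meissner polyhedra, \emph{Acta Math. Hungar.} 151 (2017).

\bibitem{NN} S.~Negami and A.~Nakamoto, Diagonal transformations of graphs on closed surfaces, \emph{Sci. Rep. Yokohama Nat. Univ. Sect.~I} 40 (1993).

\bibitem{PP} A.~Perlstein and R.~Pinchasi, Generalized thrackles and geometric graphs in $\R^3$ with no pair of strongly avoiding edges, \emph{Graphs Combin.} 24 (2008).

\bibitem{RSZ} L.~Rastanawi, R.~Sinn and G.~M.~Ziegler, On the dimensions of the realization spaces of polytopes, \emph{Mathematika} 67 (2021).

\bibitem{Robertson} S.~A.~Robertson, \emph{Polytopes and Symmetry}, Cambridge University Press, 1984.

\bibitem{SR} E.~Steinitz and H.~Rademacher, \emph{Vorlesungen \"uber die Theorie der Polyeder}, Springer, 1934.

\bibitem{Straszewicz} S.~Straszewicz, Sur un probl\`eme g\'eom\'etrique de P.~Erd\H{o}s, \emph{Bull. Acad. Polon. Sci. Cl.~III} 5 (1957).

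\bibitem{Swanepoel} K.~J.~Swanepoel, A new proof of V\'azsonyi's conjecture, \emph{J. Combin. Theory Ser.~A} 115 (2008).

\bibitem{Whiteley} W.~Whiteley, Vertex splitting in isostatic frameworks, \emph{Structural Topology} 16 (1990).

\end{thebibliography}
\end{small}

\end{document}
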